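\documentclass[a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\UST}{\mathrm{UST}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pr}[2]{(#1\,|\,#2)}

\begin{document}
\title{\bf\large Discrete scaling spectrum and operator product expansion\\ for loop-erased random walk in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
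\maketitle

\begin{abstract}
We prove that the scaling limit of three-dimensional loop-erased random walk (LERW) has a discrete spectrum of scaling dimensions with finite multiplicities. Every bounded local observable of the curve has an asymptotic expansion, to all orders, in one family of local fields. The correlation functions of these fields are smooth and M\"obius covariant, and they satisfy an operator product expansion to all orders. As applications, we construct all multi-point Green's functions in the ball and show that the one-point function is $C^\infty$, with a complete expansion at the starting point. This confirms a conjecture of Hern\'andez-Torres, Li and Shiraishi. The main step is a compactness estimate, uniform in the mesh, for the radial transfer operators of the uniform spanning tree.
\end{abstract}

\section{Introduction}
\subsection{Background and main results}

Erasing the loops of a simple random walk in the order in which they close leaves a self-avoiding path, the loop-erased random walk (LERW) of Lawler \cite{Law80}. Its scaling limit is Brownian motion in dimensions $d\ge4$, and ${\rm SLE}_2$ in the plane \cite{Sch,LSW}. In three dimensions the scaling limit exists by the work of Kozma \cite{Koz}, but no exact solution is known.

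Let $\D$ be the open unit ball of $\R^3$. Li and Shiraishi \cite{LS} proved that LERW from $0$ to the boundary of $2^n\D$ visits the lattice point nearest to $2^nx$ with probability
\begin{equation}\label{eq:LS}
c_x\,2^{-(1+\alpha)n}\big(1+O_x(2^{-\delta n})\big),
\end{equation}
where $\alpha\in[\frac13,1)$ and $2-\alpha$ is the growth exponent of \cite{S}. This led to convergence in the natural parametrization \cite{LSnat}. Hern\'andez-Torres, Li and Shiraishi \cite{HLS} then found the leading term of the probability that the limit curve hits one or two small balls. They showed that $c_x$ is continuous, and conjectured that it is differentiable, with corresponding asymptotics for the derivative \cite[Remark 1.9]{HLS}. Most recently, Cai, Li and Shiraishi \cite{CLS} characterized the law of the limit and deduced its inversion invariance.

Physics predicts much more. According to Wilson \cite{Wil69}, Kadanoff \cite{Kad} and Polyakov \cite{Pol}, a critical model is described by a \emph{discrete} family of local fields, each with a scaling dimension. Every local observable should expand in these fields. So should every product of fields at nearby points, which is the \emph{operator product expansion} (OPE). These postulates, together with M\"obius covariance, are the starting point of conformal field theory. For LERW the relevant theory is expected to be the $O(n)$ model at $n=-2$, see \cite{WF}.

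Rigorous results on this structure at criticality mostly concern two dimensions. Examples are \cite{CHI} for the Ising model, \cite{CF} for percolation and \cite{AR} for local edge observables of the spanning tree. For the three-dimensional problem we refer to the discussions in \cite{Abd,GMR}. In this paper we prove the postulates for three-dimensional LERW, with the expansions understood as asymptotic series. We are not aware of an earlier result of this kind for a non-Gaussian critical model in three dimensions.

To state the results we need some notation. A \emph{marked domain} $(D,x)$ is a bounded connected open set $D\subset\R^3$ with smooth boundary, together with a point $x\in D$. Under $P_{D,x}$, the random compact set $K$ is the scaling limit of LERW from $x$ to $\partial D$. Let $X$ be the space of bounded measurable complex functions $f(K)$ that depend only on $K\cap\D$, with the supremum norm. We call its elements \emph{observables}, and we place them in the ball $B(z,r)$ by setting
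\[
f_{z,r}(K)=f\big((K-z)/r\big).
\]

\begin{thm}[Discrete spectrum]\label{thm:spec}
There exist a complex vector space $V$ of ``fields'', a linear operator $H$ on $V$, and multilinear correlation functions $\langle O_1(z_1)\cdots O_n(z_n)\rangle_{D,x}$ of fields $O_i\in V$, with the following properties.
\begin{itemize}
\item[(i)] $V=\bigoplus_{\Delta\in\Sigma}V_\Delta$, where $V_\Delta$ is the generalized eigenspace of $H$ for the eigenvalue $\Delta$, and $\Sigma\subset\{\re\Delta\ge0\}$. For every $M$, the space
\[
V_{\le M}:=\bigoplus_{\re\Delta\le M}V_\Delta\quad\text{is finite-dimensional.}
\]
There are bounded linear maps $X\ni f\mapsto f^\Delta\in V_\Delta$ such that $f\mapsto f^{\le M}:=\sum_{\re\Delta\le M}f^\Delta$ maps $X$ onto $V_{\le M}$.
\item[(ii)] For every marked domain, the correlation functions are $C^\infty$ functions of the distinct points $z_1,\dots,z_n\in D\setminus\{x\}$.
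\item[(iii)] For all such points, all $f_1,\dots,f_n\in X$ and every $M>0$, as $r\to0$,
\begin{equation}\label{eq:main}
E_{D,x}\Big[\prod_{i=1}^n(f_i)_{z_i,r}\Big]=\Big\langle\prod_{i=1}^n\big(r^Hf_i^{\le M}\big)(z_i)\Big\rangle_{D,x}+O\Big(r^M\prod_{i=1}^n\|f_i\|\Big),
\end{equation}
locally uniformly in $(z_1,\dots,z_n)$.
\end{itemize}
\end{thm}

On $V_\Delta$, the operator $r^H$ is $r^\Delta$ times a polynomial in $\log r$. Hence \eqref{eq:main} is an expansion in powers and logarithms. The set $\Sigma$ of \emph{scaling dimensions} does not depend on the observables, the points or the domain.

\begin{thm}[Operator product expansion]\label{thm:ope}
Let $O_1,\dots,O_n\in V$ and let $w_1,\dots,w_n\in\D$ be distinct. There exist fields $C_\Delta\in V_\Delta$, $\Delta\in\Sigma$, depending only on these data, such that the following holds. For every marked domain, all distinct $z,z_1,\dots,z_l\in D\setminus\{x\}$, all $O'_1,\dots,O'_l\in V$ and every $M>0$, as $\varepsilon\to0$,
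\begin{equation}\label{eq:ope}
\Big\langle\prod_{i=1}^n(\varepsilon^HO_i)(z+\varepsilon w_i)\prod_{j=1}^lO'_j(z_j)\Big\rangle_{D,x}
=\sum_{\re\Delta\le M}\Big\langle(\varepsilon^HC_\Delta)(z)\prod_{j=1}^lO'_j(z_j)\Big\rangle_{D,x}+O(\varepsilon^M).
\end{equation}
\end{thm}

Let $\varphi$ be a M\"obius map of $\R^3\cup\{\infty\}$ that is finite on $\overline D$, and let $|\varphi'|$ be its local dilation factor. Harmonic measure is not M\"obius invariant in three dimensions. It has to be corrected by the weight
\[
W_\varphi(K)=|\varphi'(\text{endpoint of $K$ on }\partial D)|^{1/2}\big/|\varphi'(x)|^{1/2}.
\]
Correlation functions containing such a bounded factor are defined in Section \ref{sec:corr}.

\begin{thm}[M\"obius covariance]\label{thm:mob}
For every M\"obius map $\varphi$ and every $z\in\R^3$ with $\varphi(z)\ne\infty$, there is a linear map $\varphi_z^*:V\to V$ such that, whenever $\varphi$ is finite on $\overline D$,
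\begin{equation}\label{eq:mob}
\Big\langle\prod_{i=1}^nO_i(\varphi(z_i))\Big\rangle_{\varphi(D),\varphi(x)}=\Big\langle\prod_{i=1}^n(\varphi^*_{z_i}O_i)(z_i)\;W_\varphi\Big\rangle_{D,x}.
\end{equation}
The map $\varphi_z^*$ preserves each $V_{\le M}$, and equals $\lambda^{-H}$ if $\varphi(w)=\lambda w+a$ with $\lambda>0$. If $T$ is the similarity tangent to $\varphi$ at $z$, then $\varphi_z^*-T_z^*$ maps $V_{\le M}$ into $V_{\le M-1}$.
\end{thm}

The exponent in \eqref{eq:LS} is one point of $\Sigma$, and the constant $c_x$ is the one-point function of a field of that dimension.

\begin{cor}\label{cor}
There are a field $\psi\in V_{1+\alpha}$ and a constant $\delta>0$ such that the following holds.
\begin{itemize}
\item[(i)] For every $n$ and all distinct $z_1,\dots,z_n\in\D\setminus\{0\}$,
\[
P_{\D,0}\big(K\text{ meets each }B(z_i,r)\big)=r^{n(1+\alpha)}\Big(\langle\psi(z_1)\cdots\psi(z_n)\rangle_{\D,0}+O(r^\delta)\Big).
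\]
Moreover, $\langle\psi(x)\rangle_{\D,0}$ is a positive constant multiple of $c_x$. In particular, $x\mapsto c_x$ is $C^\infty$ on $\D\setminus\{0\}$.
\item[(ii)] Write $c_x=c(|x|)$. There are a set $\Sigma^\circ\subset\{\re\omega\ge0\}$, finite in each half-plane $\{\re\omega\le M\}$, and polynomials $P_\omega$ such that, for every $M$,
\begin{equation}\label{eq:cx}
c(t)=t^{-1-\alpha}\Big(\sum_{\omega\in\Sigma^\circ,\ \re\omega\le M}t^\omega P_\omega(\log t)+O(t^M)\Big)\qquad(t\to0).
\end{equation}
This expansion can be differentiated any number of times. As $t\to1$, for a constant $b_2>0$ and every $j\ge0$,
\[
c^{(j)}(t)=b_2\frac{d^j}{dt^j}(1-t)^{1-\alpha}+O\big((1-t)^{1-\alpha-j+\delta}\big).
\]
\item[(iii)] $\Sigma$ contains $1+\alpha+k$ for every integer $k\ge0$.
\end{itemize}
\end{cor}

\begin{rem}
We do not prove that the series converge or that $\Sigma$ is real, and we do not compute $\alpha$. We allow $H$ to have Jordan blocks, as is expected of a logarithmic conformal field theory.
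\end{rem}

\subsection{A few words on the proofs}

The couplings of \cite{LS,HLS} show that the influence of one scale on a distant one is approximately of rank one. This gives a leading term and a small power in the error. We show instead that, for every $M$, this influence is of \emph{finite rank} up to an error $r^M$.

\begin{itemize}
\item We view LERW as a branch of the uniform spanning tree and reveal the tree from the outside inwards. The connections induced on the boundaries of nested cubes form a Markov chain. Its state space grows rapidly as the mesh shrinks.
\item The tree is determinantal, and a boundary condition changes its kernel by a projection onto a space of harmonic gradients. By regularity of harmonic functions, the laws of the tree in an inner cube form a totally bounded family in total variation, uniformly in the mesh (Lemma \ref{lem:tv}).
\item The branch is a non-local function of the tree, so we must also control connections. In three dimensions, the number of clusters crossing a shell is tight (Lemma \ref{lem:cross}). Given the edges in the shell, the outside can therefore transmit only one of boundedly many connection patterns.
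\item These two facts make the singular values of the one-step transition operators tend to zero, uniformly in the scale. We never take a limit of these operators. Instead, we deduce that large determinants of correlations decay very fast (Proposition \ref{prop:det}), and this statement passes directly to the scaling limit.
\item By Hadamard's theorem on Hankel determinants, the generating functions of correlations are then meromorphic in the whole plane. Their poles give $\Sigma$, and their principal parts give $V$.
\item A field can be approximated, to any order in $r$, by an observable in a ball of radius $r$ whose norm is a \emph{fixed} power of $1/r$. This reduces multi-point functions, the OPE and M\"obius covariance to the expansion in a single ball.
\end{itemize}

Section \ref{sec:pre} collects notation and the results we quote. Section \ref{sec:spec} constructs the spectrum, assuming the determinant bound. That bound is proved in Section \ref{sec:transfer}. Section \ref{sec:corr} contains the proofs of the three theorems and of Corollary \ref{cor}.

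\section{Notation and known facts}\label{sec:pre}
\subsection{Notation and conventions}\label{sec:not}

We write $B(z,r)$ for open Euclidean balls. Constants $c,C$ may change from line to line.

Let $U\subset\R^3$ be open. A \emph{cylinder function in $U$} is a function of a non-empty compact set $K$ of the form
\[
F\big(\max\nolimits_K\chi_1,\dots,\max\nolimits_K\chi_l\big),
\]
where $F$ is bounded and Lipschitz, and the $\chi_i\ge0$ are Lipschitz with compact support in $U$. These functions are continuous for the Hausdorff metric and form an algebra. Let $X(U)$ be the Banach space of bounded functions that are measurable for the $\sigma$-field they generate. Thus $X=X(\D)$.

Let $X_{\rm reg}\subset X$ be the span of the functions $K\mapsto\int\chi(v)f(K-v)\,dv$. Here $f$ is a cylinder function in $\D$, and $\chi$ is smooth and supported so close to $0$ that all the translates of $f$ involved are cylinder functions in $\D$. For $f\in X_{\rm reg}$, the map $v\mapsto f(K-v)$ is smooth, and each of its derivatives is bounded uniformly in $K$.

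For an integer $\rho\ge1$, let $\Lambda(\rho)=[-\rho,\rho]^3\cap\Z^3$ and $\partial\Lambda(\rho)=\{v\in\Z^3:|v|_\infty=\rho\}$. Let $E(\rho)$ be the set of edges with both ends in $\Lambda(\rho)$.

\subsection{LERW and the uniform spanning tree}\label{sec:ust}

For a finite set $A\subset\Z^3$, identify all vertices outside $A$ to a single root $\dagger$. Let $\cT$ be the uniform spanning tree of the resulting graph, viewed as a set of edges of $\Z^3$. By Wilson's algorithm \cite{Wil96}, the path $\gamma_a$ in $\cT$ from $a\in A$ to $\dagger$ is a LERW. Given finitely many such paths, the path from a further vertex to their union is the loop-erasure of a walk stopped on hitting that union.

For a partition $\xi$ of $\partial\Lambda(\rho)$, let $\UST^\xi_\rho$ be the uniform spanning tree measure on $(\Lambda(\rho),E(\rho))$ with each block of $\xi$ identified to a point. The following \emph{Markov property} is immediate from uniformity. If $\Lambda(\rho)\subset A$, then given $\cT\setminus E(\rho)$, the law of $\cT\cap E(\rho)$ is $\UST^\xi_\rho$, where $\xi$ records the connections in $\cT\setminus E(\rho)$.

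For a symmetric matrix $0\le\sK\le I$, write $\mathbf P^{\sK}$ for the determinantal measure with kernel $\sK$. We use two facts, both presented in \cite[Section 2]{Lyo}.
\begin{itemize}
\item The uniform spanning tree of a finite connected graph is determinantal. Its kernel is the orthogonal projection onto the space of gradients \cite{BP}.
\item If $0\le\sK\le\sK'\le I$, then $\mathbf P^{\sK}$ and $\mathbf P^{\sK'}$ can be coupled so that the first set is contained in the second. The expected size of the difference is then ${\rm tr}(\sK'-\sK)$.
\end{itemize}

We also need the hittability of three-dimensional LERW.

\begin{lem}[{\cite[Lemma 4.6]{Koz}; see also \cite[Lemma 3.2]{SS}}]\label{lem:hit}
For every $L\ge1$ there exist $\eta>0$ and $C<\infty$ with the following property. Let $S$ be a simple random walk from $0$ and let $r>s>1$. With probability at least $1-C(s/r)^L$, the following holds for every $T$ such that $\LE(S[0,T])\not\subset\overline B(0,r)$. An independent walk from $0$, stopped on leaving $\overline B(0,r)$, avoids $\LE(S[0,T])\setminus\overline B(0,s)$ with probability at most $(s/r)^\eta$.
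\end{lem}

By Harnack's inequality, the second walk may start anywhere in $\overline B(0,s/2)$, at the cost of a constant factor in the last bound.

\subsection{The scaling limit}

\begin{thm}[{\cite[Theorem 1.1]{CLS}, building on \cite{Koz,SS}}]\label{thm:CLS}
Let $(D,0)$ be a marked domain. As $N\to\infty$, LERW on $N^{-1}\Z^3$ from $0$ to the complement of $D$ converges in law for the Hausdorff metric. Among laws of curves $K$ from $0$ to $\partial D$ with a single point on $\partial D$, the limit $P_{D,0}$ is characterized as follows. Add to $K$ the loops that it meets in an independent Brownian loop soup of intensity one in $D$. Then the closure of this union has the law of the range of Brownian motion from $0$ stopped at $\partial D$.
\end{thm}

We define $P_{D,x}$ by translation. As observed in \cite{CLS}, the characterization gives covariance of the law. If $\varphi$ is a M\"obius map that is finite on $\overline D$, then
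\begin{equation}\label{eq:cov}
E_{\varphi(D),\varphi(x)}[F(K)]=E_{D,x}\big[F(\varphi(K))\,W_\varphi(K)\big].
\end{equation}
Indeed, $K$ and the decorated set have the same point on $\partial D$. Weighting by $W_\varphi$ therefore turns the Brownian motion into its Doob transform by the harmonic function $|\varphi'|^{1/2}$. By the Kelvin transform, the image of this process under $\varphi$ is a time-changed Brownian motion. The traces of the loop soup are M\"obius invariant \cite{JL}. So the weighted image law has the characterizing property in $\varphi(D)$. Except in the proof of Theorem \ref{thm:mob}, we use \eqref{eq:cov} only for translations and dilations.

The next result is needed only for Corollary \ref{cor}.

\begin{thm}[{\cite[Theorems 1.1, 1.3 and 1.4, Corollary 1.5 and Section 2.3]{HLS}}]\label{thm:HLS}
Under $P_{\D,0}$ the following holds, with positive constants $c_*,b_1,b_2,\delta_0$.
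\begin{itemize}
\item[(a)] $r^{-1-\alpha}P({\rm dist}(z,K)\le r)\to c_*c_z$ as $r\to0$, and $c_z=c(|z|)$ is radial.
\item[(b)] We have $c(t)=b_1t^{-1-\alpha}(1+O(t^{\delta_0}))$ as $t\to0$, and $c(t)=b_2(1-t)^{1-\alpha}(1+O((1-t)^{\delta_0}))$ as $t\to1$.
\item[(c)] Let $Q\subset\D$ be a dyadic cube whose distance from $\{0\}\cup\partial\D$ is at least its side length. Then $r^{-1-\alpha}\,{\rm Vol}\{z\in Q:{\rm dist}(z,K)\le r\}$ converges in $L^2$ as $r\to0$.
\end{itemize}
\end{thm}

By monotonicity in $r$, parts (a) and (c) remain true with ${\rm dist}(z,K)<r$.

\subsection{Tools from analysis}\label{sec:tools}

\begin{thm}[Hadamard \cite{Had}]\label{thm:had}
Let $F(w)=\sum_kc_kw^k$ converge near $0$. Put $\ell_0=1$ and
\[
\ell_m=\limsup_{k\to\infty}\big|\det(c_{k+i+j})_{0\le i,j<m}\big|^{1/k}.
\]
The largest disc about $0$ to which $F$ extends meromorphically with at most $m$ poles has radius $R_m=\ell_m/\ell_{m+1}$, where $0/0=\infty$.
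\end{thm}

Since $R_m$ is non-decreasing, $R_{m-1}\ge\ell_m^{-1/m}$. Hence $F$ is meromorphic in $\C$ as soon as $\ell_m^{1/m}\to0$.

We use three more standard facts.
\begin{itemize}
\item \emph{Horn's inequality.} The singular values $s_1\ge s_2\ge\cdots$ of operators between Hilbert spaces satisfy $\prod_{j\le q}s_j(AB)\le\prod_{j\le q}s_j(A)s_j(B)$.
\item \emph{Uniqueness of expansions.} A finite sum $\sum r^\Delta P_\Delta(\log r)$, with polynomials $P_\Delta$ and $\re\Delta\le M$, is $o(r^M)$ as $r\to0$ only if every $P_\Delta$ vanishes. Likewise, a finite sum $\sum\lambda^kP_\lambda(k)$ with $|\lambda|\ge e^{-M}$ is $o(e^{-Mk})$ only if every $P_\lambda$ vanishes.
\item \emph{Interpolation.} For a smooth function $\Psi$ on a ball of radius at least $\tau$, and $0\le j<k$,
\begin{equation}\label{eq:interp}
\|\nabla^j\Psi\|_\infty\le C_k\big(\tau^{-j}\|\Psi\|_\infty+\tau^{k-j}\|\nabla^k\Psi\|_\infty\big).
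\end{equation}
\end{itemize}

\section{The spectrum of scaling dimensions}\label{sec:spec}

In this section we expand an observable in one small ball, uniformly in everything that happens far from it. We state the two propositions in Section \ref{sec:3.1}, and deduce the second from the first in Section \ref{sec:3.2}.

\subsection{Setup and statements}\label{sec:3.1}

A \emph{test} is a triple $y=(D,x,g)$, where $(D,x)$ is a marked domain with $\D\subset D$, and $g\in X(\R^3\setminus\overline\D)$ has $\|g\|\le1$. It is a \emph{bulk test} if $x\notin\D$, and a \emph{tip test} if $x=0$. Throughout this section we fix one of these two kinds, and all tests are of that kind.

For $f\in X$ and $0<r\le1$, put
\[
\pr fy=E_{D,x}[fg],\qquad S_rf=f_{0,r},\qquad y^r=\big(D/r,\;x/r,\;g(r\,\cdot)\big).
\]
Then $y^r$ is again a test, and $S_rS_{r'}=S_{rr'}$. By scale invariance,
\begin{equation}\label{eq:dual}
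\pr{S_rf}y=\pr f{y^r}.
\end{equation}
The proof of the following key estimate is postponed to Section \ref{sec:transfer}.

\begin{prop}\label{prop:det}
For every $M>0$ there is an integer $p(M)$ such that, for all $m\ge p(M)$, all $f_1,\dots,f_m\in X$ of norm at most one, all tests $y_1,\dots,y_m$ and all $r\in(0,1]$,
\begin{equation}\label{eq:det}
\Big|\det\big[\pr{S_rf_i}{y_j}\big]_{i,j\le m}\Big|\le C_{M,m}\,r^{M(m-p(M))}.
\end{equation}
\end{prop}

\begin{prop}\label{prop:one}
There exist $V$, $H$ and maps $f\mapsto f^\Delta$ as in Theorem \ref{thm:spec}(i), and for every test $y$ a linear functional $\pr\cdot y$ on $V$, with the following properties.
\begin{itemize}
\item[(a)] For all $M>0$, $f\in X$, $r\in(0,1]$ and all tests $y$,
\[
\big|\pr{S_rf}y-\pr{r^Hf^{\le M}}y\big|\le C_Mr^M\|f\|.
\]
\item[(b)] We have $\pr{r^HO}y=\pr O{y^r}$, and $\|O\|:=\sup_y|\pr Oy|$ is a norm on $V$.
\item[(c)] The map $f\mapsto f^{\le M}$ sends $X_{\rm reg}$ onto $V_{\le M}$.
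\end{itemize}
\end{prop}

The objects in Theorem \ref{thm:spec} are those obtained from bulk tests. When both kinds occur, we write $V^\circ,H^\circ,\Sigma^\circ$ for those obtained from tip tests. By the Jordan form, for every $\eta>0$ and all $r\le1$,
\begin{equation}\label{eq:jordan}
\|r^HO\|\le Cr^{\re\Delta-\eta}\|O\|\quad(O\in V_\Delta),\qquad\|r^{-H}O\|\le Cr^{-L-\eta}\|O\|\quad(O\in V_{\le L}).
\end{equation}

\subsection{Proof of Proposition \ref{prop:one} assuming Proposition \ref{prop:det}}\label{sec:3.2}

Let $Y$ be the $\ell^1$ space over the set of tests. The pairing and the maps $y\mapsto y^r$ extend linearly to $Y$. Since the determinant is multilinear, \eqref{eq:det} holds for all $y_j$ in the unit ball of $Y$. Write $S=S_{1/e}$.

\medskip\noindent\emph{Step 1: a single sequence.} Fix $f\in X$ and $y\in Y$. Let $c_k=\pr{S^kf}y$ and $F(w)=\sum_kc_kw^k$. By \eqref{eq:dual},
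\[
c_{k+i+j}=\pr{S^k(S^if)}{y^{e^{-j}}}.
\]
Hence \eqref{eq:det} gives $\ell_m\le e^{-M(m-p(M))}$ for all $M$ and all $m\ge p(M)$, and so $\ell_m^{1/m}\to0$. By Theorem \ref{thm:had}, $F$ is meromorphic in $\C$. It has no pole in $\{|w|<1\}$, because $(c_k)$ is bounded.

Fix $M>0$, and subtract from $F$ its principal parts at the poles in $\{|w|\le e^M\}$. This gives
\begin{equation}\label{eq:cb}
c_k=b_k+O(e^{-(M+\eta)k}),\qquad b_k=\sum_{e^{-M}\le|\lambda|\le1}\lambda^kP_\lambda(k),
\end{equation}
where the sum is finite. For now, $\eta>0$ and the implied constant depend on $f$ and $y$. The decomposition \eqref{eq:cb} is unique. Therefore $B_M(f,y):=b_0$ is bilinear, and
\[
b_k=B_M(S^kf,y),\qquad B_M(S_rf,y)=B_M(f,y^r).
\]
Let $X_M=\{f:B_M(f,y)=0\text{ for all }y\in Y\}$ and $V^M=X/X_M$. Every $S_r$ preserves $X_M$, so it acts on $V^M$.

\medskip\noindent\emph{Step 2: $\dim V^M\le2p(2M)$.} Let $f_1,\dots,f_l$ be linearly independent modulo $X_M$. Choose $y_1,\dots,y_l\in Y$ with $\det[B_M(f_i,y_j)]\ne0$. Let $X'$ be the span of all $S^kf_i$, and $Y'$ the span of all $y_j^{e^{-k}}$.

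The finitely many sequences $k\mapsto B_M(S^kf_i,y_j)$ satisfy a common linear recurrence. So there is a non-zero polynomial $Q$, with all roots of modulus at least $e^{-M}$, such that $B_M(Q(S)X',Y')=0$. The quotient of $X'$ by the annihilator of $Y'$ thus has a finite dimension $d\ge l$. The operator $S$ acts on this quotient by a matrix $\mathsf A$ whose eigenvalues have modulus at least $e^{-M}$.

Choose $f'_i\in X'$ representing a basis of the quotient, and $y'_j\in Y'$ representing the dual basis. Then
\[
\big[\pr{S^kf'_i}{y'_j}\big]_{i,j\le d}=\mathsf A^k+O(e^{-(M+\eta)k})
\]
for some $\eta>0$. Since $\|\mathsf A^{-k}\|=O(k^de^{Mk})$, the determinant of this matrix is $(1+o(1))(\det\mathsf A)^k$. Its modulus is at least $\frac12e^{-Mdk}$ for large $k$. If $d\ge p(2M)$, comparison with \eqref{eq:det} at order $2M$ gives $Md\ge2M(d-p(2M))$. In all cases, $l\le d\le2p(2M)$.

Applying \eqref{eq:cb} to an eigenvector shows that the eigenvalues of $S$ on $V^M$ have modulus in $[e^{-M},1]$.

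\medskip\noindent\emph{Step 3: uniformity.} Now let $Q$ be the characteristic polynomial of $S$ on $V^{M+1}$, and let $d$ be its degree. Then $Q(S)X\subset X_{M+1}$, so $\sup_ke^{(M+1)k}|\pr{S^kQ(S)f}y|<\infty$ for every $f$ and $y$. Applying the uniform boundedness principle in $Y$ and then in $X$, we get
\[
|\pr{S^kQ(S)f}y|\le Ce^{-(M+1)k}\|f\|\|y\|.
\]
The number $\pr{S^kQ(S)f}y$ is the coefficient of $w^{k+d}$ in $Q^*(w)F(w)$, where $Q^*(w)=w^dQ(1/w)$.

Choose $M'\in(M,M+1)$ so that $Q^*$ has no zero in $\{e^M<|w|\le e^{M'}\}$. Then $F$ has no pole there, and $|F|\le C\|f\|\|y\|$ on $\{|w|=e^{M'}\}$. By the residue theorem,
\begin{equation}\label{eq:unif}
|c_k-b_k|=\Big|\frac1{2\pi i}\oint_{|w|=e^{M'}}\frac{F(w)}{w^{k+1}}\,dw\Big|\le Ce^{-M'k}\|f\|\|y\|.
\end{equation}
Taking $k=0$ shows that $B_M$ is bounded. In particular, $X_M$ is closed, and the tests themselves separate the points of $V^M$. Writing $r=e^{-k}r'$ with $r'\in(1/e,1]$ and applying \eqref{eq:unif} to $S_{r'}f$, we obtain
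\begin{equation}\label{eq:unif2}
|\pr{S_rf}y-B_M(S_rf,y)|\le Cr^M\|f\|\|y\|.
\end{equation}

Let $\sum_ja_{j,k}\lambda^j$ be the reduction of $\lambda^{-k}$ modulo the characteristic polynomial of $S$ on $V^M$. Then $a_{j,k}=O(k^{\dim V^M}e^{Mk})$ and $b_0=\sum_ja_{j,k}b_{k+j}$. By \eqref{eq:unif},
\begin{equation}\label{eq:limit}
B_M(f,y)=\lim_{k\to\infty}\sum_{j<\dim V^M}a_{j,k}\pr{S^{k+j}f}y,\qquad\text{uniformly for }\|f\|,\|y\|\le1.
\end{equation}

\medskip\noindent\emph{Step 4: the generator.} By \eqref{eq:limit} and Fubini's theorem, the action of $S_{e^{-t}}$ on $V^M$ is a measurable function of $t\ge0$. It is a semigroup of matrices, and they are invertible because $S$ is. Hence it equals $e^{-tH}$ for a matrix $H$, whose eigenvalues satisfy $0\le\re\Delta\le M$.

Let $M_1<M$. By uniqueness in \eqref{eq:cb}, the form $B_{M_1}$ is obtained from $B_M$ by projecting onto the generalized eigenspaces with $\re\Delta\le M_1$. This identifies $V^{M_1}$ with the sum of these eigenspaces, compatibly with $H$ and with the pairings. Let $V$ be the increasing union of the spaces $V^M$, so that $V_{\le M}=V^M$. Let $f^{\le M}$ be the class of $f$, and put $\pr{f^{\le M}}y=B_M(f,y)$. Then Theorem \ref{thm:spec}(i) and part (b) hold, and part (a) is \eqref{eq:unif2}.

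\medskip\noindent\emph{Step 5: regular observables.} By \eqref{eq:limit} and dominated convergence, $f\mapsto f^{\le M}$ is continuous along bounded pointwise convergent sequences. Consider the set of $f\in X$ such that $f^{\le M}$ lies in the image of $X_{\rm reg}$. It is a vector space that is closed under bounded pointwise limits. By mollification it contains all cylinder functions in $\D$. By the monotone class theorem it is all of $X$, which proves (c). \qed

\section{Transfer operators}\label{sec:transfer}

This section proves Proposition \ref{prop:det}. We first reduce it to a lattice statement. We then prove two lemmas about the spanning tree in Sections \ref{sec:4.2} and \ref{sec:4.3}, and combine them in Section \ref{sec:4.4}.

\subsection{The lattice estimate and the proof of Proposition \ref{prop:det}}

Write $E_{A,a}$ for expectation with respect to the tree $\cT$ of Section \ref{sec:ust}, with $\gamma=\gamma_a$.

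\begin{prop}\label{prop:lat}
For every $M>0$ there is an integer $p$ with the following property. Let $\rho,u\ge1$ and $m\ge p$ be integers. For $j\le m$, let $A_j\supset\Lambda(64^u\rho)$ be finite and let $a_j\in A_j$. Assume that either all $a_j\notin\Lambda(64^u\rho)$, or all $a_j=0$. Then, for all functions $f_i,g_j$ of edge sets that are bounded by one,
\begin{equation}\label{eq:lat}
\Big|\det\Big[E_{A_j,a_j}\big[f_i(\gamma\cap E(\rho))\,g_j(\gamma\setminus E(64^u\rho))\big]\Big]_{i,j\le m}\Big|\le C_{M,m}\,64^{-Mu(m-p)}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:det} given Proposition \ref{prop:lat}]
We may assume $r\le1/256$. Let $y_j=(D_j,x_j,g_j)$. For fixed $r$ only finitely many laws are involved. By approximation in $L^1$, we may therefore assume that all $f_i$ and $g_j$ are cylinder functions bounded by one.

Let $u$ be the largest integer with $64^ur\le1/4$, so that $64^{-u}\le256r$. For large $N$, let $\rho=\lceil rN\rceil$, let $a_j$ be a lattice point nearest to $Nx_j$, and let $A_j=a_j+(N(D_j-x_j)\cap\Z^3)$. Then $64^u\rho\le N/2$, and the assumptions of Proposition \ref{prop:lat} hold. Moreover, $(S_rf_i)(\gamma/N)$ is a function of $\gamma\cap E(\rho)$, and $g_j(\gamma/N)$ is a function of $\gamma\setminus E(64^u\rho)$. Let $N\to\infty$ in \eqref{eq:lat} and apply Theorem \ref{thm:CLS}.
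\end{proof}

\subsection{Compactness in the boundary condition}\label{sec:4.2}

We first note that any two kernels on the same finite set satisfy
\begin{equation}\label{eq:tvtrace}
d_{\rm TV}(\mathbf P^{\sK},\mathbf P^{\sK'})\le\|\sK-\sK'\|_1,
\end{equation}
where $\|\cdot\|_1$ is the trace norm. If $\sK\le\sK'$, this follows from the monotone coupling. In general, we may assume by continuity that both spectra lie in $(0,1)$. Split $\sK'-\sK=\mathsf B_+-\mathsf B_-$ into its positive and negative parts. Pass from $\sK$ to $\sK'$ by alternately adding $\mathsf B_+/l$ and subtracting $\mathsf B_-/l$, $l$ times each. For large $l$, all intermediate matrices lie between $0$ and $I$. Summing the $2l$ monotone bounds gives \eqref{eq:tvtrace}.

\begin{lem}\label{lem:tv}
Let $\nu^\xi$ be the law of $\cT\cap E(2\rho)$ under $\UST^\xi_{8\rho}$. Let ${\rm w}$ be the partition with a single block.
\begin{itemize}
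\item[(a)] The laws $\nu^{\rm w}$ and $\nu^\xi$ can be coupled so that the second set contains the first, and the expected number of additional edges is at most a universal constant.
\item[(b)] For every $\varepsilon>0$ there is $L(\varepsilon)<\infty$ such that, for every $\rho$, the family $\{\nu^\xi\}_\xi$ is covered by $L(\varepsilon)$ total variation balls of radius $\varepsilon$.
\end{itemize}
\end{lem}

\begin{proof}
Orient all edges in the positive coordinate directions. The kernel of $\UST^\xi_{8\rho}$ is the projection in $\ell^2(E(8\rho))$ onto the gradients of functions that are constant on each block of $\xi$.

Let $\cH$ be the space of gradients of functions on $\Lambda(8\rho)$ that are harmonic off $\partial\Lambda(8\rho)$. It is orthogonal to the gradients of functions vanishing on $\partial\Lambda(8\rho)$. Subtracting from a function the harmonic extension of its boundary values, we see that the projection for $\xi$ equals the projection for ${\rm w}$ plus the projection $\Pi^\xi$ onto a subspace of $\cH$. So the kernel of $\nu^\xi$ is
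\[
\sK^\xi=\sK^{\rm w}+J\Pi^\xi J^*,
\]
where $J:\cH\to\ell^2(E(2\rho))$ is restriction.

For $e\in E(2\rho)$, let $j_e\in\cH$ represent evaluation at $e$. Each of the three components of an element of $\cH$ is a harmonic function on $\Lambda(6\rho)$. The mean value and difference estimates for discrete harmonic functions \cite[Section 6.3]{LL} give
\[
\|j_e\|\le C\rho^{-3/2},\qquad\|j_e-j_{e'}\|\le C|e-e'|\,\rho^{-5/2}\quad\text{for parallel edges }e,e',
\]
where $|e-e'|$ is the distance between the midpoints. Thus the Hilbert--Schmidt norm of $J$ satisfies $\|J\|_2^2=\sum_e\|j_e\|^2\le C$. It follows that $\sK^\xi\ge\sK^{\rm w}$ and ${\rm tr}(\sK^\xi-\sK^{\rm w})\le C$, which proves (a).

For $\eta\in(0,1)$, divide $E(2\rho)$ into at most $C\eta^{-3}$ classes of parallel edges at mutual distance at most $\eta\rho$. Pick one edge $e$ from each class, and let $R$ be the projection onto the span of the corresponding vectors $j_e$. Then $\|J-JR\|_2^2=\sum_e\|j_e-Rj_e\|^2\le C\eta^2$. Therefore
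\[
\|\sK^\xi-\sK^{\xi'}\|_1\le C\eta+C\|R\Pi^\xi R-R\Pi^{\xi'}R\|.
\]
The operators $R\Pi^\xi R$ are contractions on a space of dimension at most $C\eta^{-3}$. They can be divided into sets of diameter at most $\eta$, whose number is bounded in terms of $\eta$ alone. Together with \eqref{eq:tvtrace}, this proves (b).
\end{proof}

\subsection{Crossing clusters}\label{sec:4.3}

For $\rho<\rho'$, consider the graph on $\{\rho\le|v|_\infty\le\rho'\}$ with edge set $\cT\cap(E(\rho')\setminus E(\rho))$. We call its components \emph{clusters}. A cluster is \emph{crossing} if it meets both $\partial\Lambda(\rho)$ and $\partial\Lambda(\rho')$. Let $\cN(\rho,\rho')$ be the number of crossing clusters.

The next lemma is a version of Schramm's finiteness argument \cite{Sch}; see also \cite{ABNW} and, in three dimensions, \cite{ACHS}.

\begin{lem}\label{lem:cross}
For every $\varepsilon>0$ there is $n(\varepsilon)$ such that $\UST^\xi_{8\rho}\big(\cN(\rho,2\rho)>n(\varepsilon)\big)\le\varepsilon$ for all $\rho$ and $\xi$.
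\end{lem}

\begin{proof}
Adding an edge increases $\cN$ by at most one. By Lemma \ref{lem:tv}(a), it suffices to treat $\xi={\rm w}$. This is the tree of Section \ref{sec:ust} for $A=\Lambda(8\rho-1)$.

Let $s_k=4^{-k}\rho$ and $r_k=2^{-k}\rho$, and let $k_0$ be a large constant. If $\rho\le4^{k_0}$, then $\cN$ is bounded deterministically. Otherwise, let $k_1\ge k_0$ be the largest $k$ with $s_k>1$. For $k_0\le k\le k_1+1$, let $U_k$ be a maximal $(s_k/2)$-separated subset of $A$. Then $|U_k|\le C64^k$ and $U_{k_1+1}=A$. Let $\cT_k$ be the union of $\dagger$ and the branches $\gamma_w$ for $w\in U_{k_0}\cup\dots\cup U_k$.

Call $\cT_k$ \emph{good} if a walk from any $v\in A$ hits $\cT_k$ before travelling a distance $C_0r_k$ with probability at least $1/2$. We claim that, if $C_0$ and $k_0$ are large,
\begin{equation}\label{eq:good}
P(\cT_k\text{ is not good})\le C2^{-k},\qquad k_0\le k\le k_1.
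\end{equation}
Apply Lemma \ref{lem:hit}, with $L=7$, $s=s_k$ and $r=r_k$, to each $\gamma_w$ with $w\in U_k$. Its conclusion holds for all of them outside an event of probability $C64^k2^{-7k}$. Given $v$, choose $w\in U_k$ within distance $s_k/2$ of $v$. If $\gamma_w$ leaves $\overline B(w,r_k)$, the walk from $v$ hits $\gamma_w$ by the time it leaves this ball with probability at least $1-C2^{-\eta k}$. If it does not, then $v$ is within distance $2r_k$ of a face of the cube, and gambler's ruin applies. This proves \eqref{eq:good}.

Condition on a good $\cT_k$. By Wilson's algorithm and the strong Markov property, the path from a given $w\in U_{k+1}$ to $\cT_k$ has diameter larger than $Ckr_k$ with probability at most $2^{-7k}$. Every vertex of $\cT_{k+1}\setminus\cT_k$ lies on such a path. We take a union bound over $w$ and $k$. With probability at least $1-C2^{-k_0}$, the path from each vertex of $A$ to $\cT_{k_0}$ then has diameter at most $\sum_{k\ge k_0}Ckr_k\le\rho/4$.

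Assume that this event occurs. Each crossing cluster contains a path of diameter at least $\rho$. This path is the union of two paths directed towards $\dagger$, and one of them has diameter at least $\rho/2$. The part of that path in $\cT_{k_0}$ has diameter at least $\rho/4$ and lies on a single branch $\gamma_w$ with $w\in U_{k_0}$. Hence
\[
\cN(\rho,2\rho)\le\sum_{w\in U_{k_0}}Z_w,
\]
where $Z_w$ is the maximal number of disjoint subpaths of $\gamma_w$ of diameter at least $\rho/4$.

Realize $\gamma_w$ as the loop-erasure of a walk, and consider the successive times at which the walk has moved a distance $\rho/8$. Disjoint subpaths counted by $Z_w$ correspond to disjoint time intervals, each containing one of these times. So $E[Z_w]\le C$. We conclude that $P(\cN(\rho,2\rho)>n)\le C2^{-k_0}+C64^{k_0}/n$. It remains to choose first $k_0$ and then $n$ large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lat}}\label{sec:4.4}

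For $0\le k\le2u$, put
\[
\rho_k=8^{2u-k}\rho,\qquad\Lambda_k=\Lambda(\rho_k),\qquad E_k=E(\rho_k),\qquad\cG_k=\sigma(\cT\setminus E_k).
\]
The outer $u$ shells serve to localize the dependence of $g_j$ on the interior. The inner $u$ shells serve to reduce the rank. In Steps 1 and 2 we work with one triple $(A_j,a_j,g_j)$ and drop the index $j$.

\medskip\noindent\emph{Step 1: finitely many marks.} Let $n=n(64^{-M})$ be given by Lemma \ref{lem:cross}, and let $\Omega=\{\cN(\rho_u,\rho_0)\le n\}$. Distinct crossing clusters of a shell contain distinct crossing clusters of any subshell. So $\cN(\rho_u,\rho_0)\le\cN(\rho_{k+1},2\rho_{k+1})$ for every $k<u$, and the right side is $\cG_{k+1}$-measurable. The Markov property and Lemma \ref{lem:cross} give
\begin{equation}\label{eq:Omega}
P(\Omega^c)\le64^{-Mu}.
\end{equation}

Choose marks $v_1,\dots,v_n\in\partial\Lambda_0$ in a $\cG_u$-measurable way so that, on $\Omega$, every cluster crossing from $\partial\Lambda_0$ to $\partial\Lambda_u$ contains a mark. Put $v_0=0$. Let $\pi$ be the partition of $\{0,\dots,n\}$ that records which of $v_0,\dots,v_n$ are connected in $\cT\cap E_0$.

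A non-crossing cluster that meets $\partial\Lambda_0$ is a whole component of $\cT\cap E_0$. So on $\Omega$, the pair $(\cT\setminus E_u,\pi)$ determines which points of $\partial\Lambda_0\cup\{0\}$ are connected in $\cT\cap E_0$. It therefore determines the tree obtained from $\cT$ by contracting $\cT\cap E_0$. In that tree, the path between the images of $a$ and $\dagger$ is $\gamma\setminus E_0$. Consequently
\begin{equation}\label{eq:gsplit}
g(\gamma\setminus E_0)\mathbf 1_\Omega=\sum_\varpi g_\varpi\mathbf 1\{\pi=\varpi\},
\end{equation}
where $\varpi$ runs over the partitions of $\{0,\dots,n\}$, and each $g_\varpi$ is $\cG_u$-measurable and bounded by one. Let $\kappa$ be the number of these partitions. It depends only on $M$.

\medskip\noindent\emph{Step 2: a Markov chain.} For $u\le k\le2u$, define the state $\sigma_k=(\xi_k,\zeta_k)$ as follows.
\begin{itemize}
\item $\xi_k$ is the partition of $\partial\Lambda_k$, together with two labels for $a$ and $\dagger$, given by the connections in $\cT\setminus E_k$. The label for $a$ is omitted when $a=0$.
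\item $\zeta_k$ is the partition of $\partial\Lambda_k$, together with $n$ labels for $v_1,\dots,v_n$, given by the connections in $\cT\cap(E_0\setminus E_k)$.
\end{itemize}
The state $\sigma_k$ is $\cG_k$-measurable, and it determines the conditional law of $\cT\cap E_k$ given $\cG_k$. The state $\sigma_{k+1}$ is obtained from $\sigma_k$ by adding the connections of $\cT\cap(E_k\setminus E_{k+1})$. Hence $(\sigma_k)$ is a Markov chain for the filtration $(\cG_k)$, and its transition matrices $\mathsf P_k$ \emph{do not depend on $(A,a)$}.

The partition $\pi$ is a function of $\zeta_{2u}$ and $\cT\cap E_{2u}$. By contracting $\cT\setminus E_{2u}$, we see that $\gamma\cap E_{2u}$ is a function of $\xi_{2u}$ and $\cT\cap E_{2u}$. So there are functions $F_{i,\varpi}$, bounded by one and independent of $(A,a)$, such that
\[
E\big[f_i(\gamma\cap E_{2u})\mathbf 1\{\pi=\varpi\}\,\big|\,\cG_{2u}\big]=F_{i,\varpi}(\sigma_{2u}).
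\]
Put $\mathsf T=\mathsf P_u\cdots\mathsf P_{2u-1}$. By \eqref{eq:Omega} and \eqref{eq:gsplit}, the $(i,j)$ entry of the matrix in \eqref{eq:lat} differs by at most $64^{-Mu}$ from
\begin{equation}\label{eq:entry}
\sum_\varpi E_{A_j,a_j}\big[g_{j,\varpi}\,(\mathsf TF_{i,\varpi})(\sigma_u)\big].
\end{equation}

\medskip\noindent\emph{Step 3: domination of one transition.} We claim that for every $\varepsilon>0$ we can write $\mathsf P_k=\mathsf P'+\mathsf P''$, with non-negative matrices satisfying
\begin{equation}\label{eq:doeblin}
\sum_{\sigma'}\max_\sigma\mathsf P'(\sigma,\sigma')\le C_{\varepsilon,n},\qquad\max_\sigma\sum_{\sigma'}\mathsf P''(\sigma,\sigma')\le2\varepsilon.
\end{equation}
The constant does not depend on $k$, $u$ or $\rho$.

Let $\omega=\cT\cap E(2\rho_{k+1})$. It determines the clusters of the shell between $\partial\Lambda_{k+1}$ and $\partial\Lambda(2\rho_{k+1})$. Let $\cN(\omega)$ be the number of crossing ones. A non-crossing cluster that meets $\partial\Lambda_{k+1}$ is a whole component of $\cT\setminus E_{k+1}$, and it carries no label. So, given $\omega$, each of $\xi_{k+1}$ and $\zeta_{k+1}$ is determined by a partition of the crossing clusters and the labels. It follows that $\sigma_{k+1}$ belongs to a set $\mathcal S(\omega)$ that does not depend on $\sigma_k$, and whose size is bounded in terms of $\cN(\omega)$ and $n$.

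Let $\nu_1,\dots,\nu_{L(\varepsilon)}$ be the centres of the balls in Lemma \ref{lem:tv}(b). Given $\sigma_k=\sigma$, let $\nu^\sigma$ be the law of $\omega$, and choose a centre $\nu_l$ within distance $\varepsilon$ of it. Define
\[
\mathsf P'(\sigma,\sigma')=\sum_{\omega:\ \cN(\omega)\le n(\varepsilon)}\min\{\nu^\sigma(\omega),\nu_l(\omega)\}\;P(\sigma_{k+1}=\sigma'\,|\,\sigma_k=\sigma,\ \omega).
\]
Then $\mathsf P'\le\mathsf P_k$, and by Lemma \ref{lem:cross} the missing mass is at most $2\varepsilon$. Moreover,
\[
\mathsf P'(\sigma,\sigma')\le\sum_{l\le L(\varepsilon)}\ \sum_{\omega:\ \cN(\omega)\le n(\varepsilon)}\nu_l(\omega)\mathbf 1\{\sigma'\in\mathcal S(\omega)\}.
\]
The right side does not depend on $\sigma$, and its sum over $\sigma'$ is bounded in terms of $\varepsilon$ and $n$. This proves \eqref{eq:doeblin}.

\medskip\noindent\emph{Step 4: singular values.} Let $\mu_u$ be the average of the laws of $\sigma_u$ under the $m$ pairs $(A_j,a_j)$, and let $\mu_{k+1}=\mu_k\mathsf P_k$. We view $\mathsf P_k$ as a contraction from $L^2(\mu_{k+1})$ to $L^2(\mu_k)$. By \eqref{eq:doeblin}, the Hilbert--Schmidt norm of $\mathsf P'$ satisfies
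\[
\|\mathsf P'\|_2^2=\sum_{\sigma':\,\mu_{k+1}(\sigma')>0}\ \sum_\sigma\frac{\mu_k(\sigma)\mathsf P'(\sigma,\sigma')^2}{\mu_{k+1}(\sigma')}\le\sum_{\sigma'}\max_\sigma\mathsf P'(\sigma,\sigma')\le C_{\varepsilon,n}.
\]
By the Cauchy--Schwarz inequality, $|\mathsf P''F|^2\le2\varepsilon\,\mathsf P_k|F|^2$ pointwise, so $\|\mathsf P''\|\le\sqrt{2\varepsilon}$. Therefore
\[
s_q(\mathsf P_k)\le\theta_q:=\inf_{\varepsilon>0}\Big(\sqrt{2\varepsilon}+\sqrt{C_{\varepsilon,n}/q}\Big).
\]
The sequence $\theta_q$ depends only on $M$ and tends to zero. Choose $q=q(M)$ with $(\theta_1\cdots\theta_q)^{1/q}\le64^{-M}$. Horn's inequality gives
\[
s_q(\mathsf T)\le\big(s_1(\mathsf T)\cdots s_q(\mathsf T)\big)^{1/q}\le(\theta_1\cdots\theta_q)^{u/q}\le64^{-Mu}.
\]

So $\mathsf T$ is within $64^{-Mu}$, in operator norm, of an operator of rank less than $q$. Each of the $m$ laws of $\sigma_u$ is bounded by $m\mu_u$. Hence replacing $\mathsf T$ by this operator changes \eqref{eq:entry} by at most $\kappa\sqrt m\,64^{-Mu}$. After the replacement, \eqref{eq:entry} is a matrix of rank at most $p:=\kappa q$.

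The matrix in \eqref{eq:lat} therefore has $s_{p+1}\le C_{M,m}64^{-Mu}$, and also $s_1\le m$. The modulus of its determinant is the product of its singular values, and \eqref{eq:lat} follows. \qed

\section{Correlation functions}\label{sec:corr}

From now on, $V$ and $H$ are those obtained from bulk tests.

\subsection{Construction and the proof of Theorem \ref{thm:spec}}

Let $B(z,R)\subset D\setminus\{x\}$, and let $g\in X(\R^3\setminus\overline B(z,R))$ with $\|g\|\le1$. For $O\in V$, define
\[
\langle O(z)\,g\rangle_{D,x}=\pr{R^{-H}O}y,\qquad\text{where }y=\Big(\frac{D-z}R,\ \frac{x-z}R,\ g(z+R\,\cdot)\Big).
\]
By Proposition \ref{prop:one}(b), this does not depend on $R$. It is linear in $g$ by \eqref{eq:limit}, so we may drop the condition $\|g\|\le1$. Proposition \ref{prop:one}(a) now reads
\begin{equation}\label{eq:oneball}
\big|E_{D,x}[f_{z,r}\,g]-\langle(r^Hf^{\le M})(z)\,g\rangle_{D,x}\big|\le C_M(r/R)^M\|f\|\|g\|,\qquad r\le R.
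\end{equation}

Let $O\in V_{\le L}$, $M\ge L$ and $R\le1$. We call a family $F_r\in X(B(z,r))$, $0<r\le R$, an \emph{$M$-approximation} of $O$ at $z$ in $(D,x)$ if, for all $g$ as above,
\begin{equation}\label{eq:approx}
\|F_r\|\le Cr^{-L-1},\qquad\big|E_{D,x}[F_r\,g]-\langle O(z)\,g\rangle_{D,x}\big|\le C(r/R)^Mr^{-L-1}\|g\|.
\end{equation}
By Proposition \ref{prop:one}(c), the map $f\mapsto f^{\le M}$ has a linear right inverse $\iota_M:V_{\le M}\to X_{\rm reg}$. By \eqref{eq:jordan} and \eqref{eq:oneball}, the family
\[
O^M_r(z):=\big(\iota_M(r^{-H}O)\big)_{z,r}
\]
is an $M$-approximation, with constant $C_{L,M}\|O\|$ for all $D$, $x$, $z$ and $R$. The essential point is that the exponent in the first bound of \eqref{eq:approx} does not depend on $M$.

\begin{lem}\label{lem:multi}
Let $O_1,\dots,O_n\in V_{\le L}$ and $M>b:=n(L+1)$. Let $R\le1$ be such that the balls $\overline B(z_i,R)$ are disjoint and contained in $D\setminus\{x\}$. Let $g\in X(\R^3\setminus\bigcup_i\overline B(z_i,R))$, and let $F_{i,r}$ be $M$-approximations of $O_i$ at $z_i$. Then
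\[
\Big\langle\prod_iO_i(z_i)\,g\Big\rangle_{D,x}:=\lim_{r\to0}E_{D,x}\Big[\prod_iF_{i,r}\;g\Big]
\]
exists, and it does not depend on $L$, $M$, $R$ or the approximations. Moreover,
\begin{equation}\label{eq:rate}
\Big|E_{D,x}\Big[\prod_iF_{i,r}\;g\Big]-\Big\langle\prod_iO_i(z_i)\,g\Big\rangle_{D,x}\Big|\le C(r/R)^Mr^{-b}\|g\|,
\end{equation}
where $C$ is $C_{n,L,M}$ times the product of the constants in \eqref{eq:approx}.
\end{lem}

\begin{proof}
Let $r'\in[r/2,r]$, and let $F'_{i,r}$ be a second choice of approximations. Replace $F_{i,r}$ by $F'_{i,r'}$ for one index $i$ at a time. The product of the remaining factors belongs to $X(\R^3\setminus\overline B(z_i,R))$ and has norm at most $Cr^{-(n-1)(L+1)}\|g\|$. By \eqref{eq:approx}, each replacement changes the expectation by at most $C(r/R)^Mr^{-b}\|g\|$.

Summing over dyadic scales gives the limit and \eqref{eq:rate}. Taking $r'=r$ shows that the limit does not depend on the approximations. Finally, an approximation remains one when $M$ or $R$ is decreased or $L$ is increased, and approximations exist for arbitrarily large $M$. So the limit does not depend on these parameters.
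\end{proof}

This defines the correlation functions, and they are multilinear. By \eqref{eq:cov} and the definition of $O^M_r$, they are invariant under translations and satisfy
\begin{equation}\label{eq:scale}
\Big\langle\prod_i(\lambda^HO_i)(\lambda z_i)\;g(\cdot/\lambda)\Big\rangle_{\lambda D,\lambda x}=\Big\langle\prod_iO_i(z_i)\;g\Big\rangle_{D,x},\qquad\lambda>0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Part (i) is contained in Proposition \ref{prop:one}.

We prove (ii) with an additional factor $g$ as in Lemma \ref{lem:multi}. On a small ball in the variables $(z_1,\dots,z_n)$, let
\[
\Phi_r=E_{D,x}\Big[\prod_i(O_i)^M_r(z_i)\;g\Big].
\]
Since $\iota_M$ takes values in $X_{\rm reg}$, the function $\Phi_r$ is smooth and $\|\nabla^k\Phi_r\|_\infty\le Cr^{-b-k}$. By \eqref{eq:rate}, $\|\Phi_r-\Phi_{r/2}\|_\infty\le Cr^{M-b}$. Applying \eqref{eq:interp} with $k=j+1$ and $\tau=r^{b+j+2}$ gives
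\[
\|\nabla^j(\Phi_r-\Phi_{r/2})\|_\infty\le C\big(r^{M-b-j(b+j+2)}+r\big).
\]
For large $M$, this is summable over dyadic $r$. The limit of $\Phi_r$ does not depend on $M$, so it is $C^j$ for every $j$. The constants depend on the domain and the points only through $R$. In particular,
\begin{equation}\label{eq:der}
\big|\nabla^j\langle O(z)\rangle_{D,x}\big|\le C_{O,j}\qquad\text{whenever }B(z,1)\subset D\setminus\{x\}.
\end{equation}

For (iii), let $M'=M+n(M+2)$ and $\tilde f_i=\iota_{M'}f_i^{\le M}$. Then $\|\tilde f_i\|\le C\|f_i\|$ and $(f_i-\tilde f_i)^{\le M}=0$. By \eqref{eq:oneball}, replacing each $f_i$ in turn by $\tilde f_i$ changes the left side of \eqref{eq:main} by $O(r^M\prod_i\|f_i\|)$.

Now $(\tilde f_i)_{z_i,r}=(O_i)^{M'}_r(z_i)$ for the field $O_i=r^Hf_i^{\le M}\in V_{\le M}$, whose norm is at most $Cr^{-1}\|f_i\|$. So \eqref{eq:rate} applies, with error $O(r^{M'-n(M+1)-n}\prod_i\|f_i\|)$. This proves \eqref{eq:main}.
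\end{proof}

\subsection{Proof of Theorem \ref{thm:ope}}

We first prove the expansion against tests. We include the case in which the points merge at the starting point of the curve.

\begin{prop}\label{prop:ope}
Let $O_1,\dots,O_n\in V$ and let $w_1,\dots,w_n\in\D$ be distinct. There are fields $C_\Delta\in V_\Delta$ such that, for every $M>0$,
\begin{equation}\label{eq:opetest}
\Big\langle\prod_i(\varepsilon^HO_i)(\varepsilon w_i)\;g\Big\rangle_{D,x}=\sum_{\re\Delta\le M}\pr{\varepsilon^HC_\Delta}y+O(\varepsilon^M)\qquad(\varepsilon\to0),
\end{equation}
uniformly over bulk tests $y=(D,x,g)$. If all $w_i\ne0$, the same holds for tip tests, with $C_\Delta\in V^\circ_\Delta$ and with $H^\circ$ in place of $H$ on the right side.
\end{prop}

\begin{proof}
The two cases have the same proof, and we write it for bulk tests. Choose $L$ so that all $O_i\in V_{\le L}$, and let $b=n(L+1)$. Put $\Gamma(y)=\langle\prod_iO_i(w_i)\,g\rangle_{D,x}$. By \eqref{eq:scale}, the left side of \eqref{eq:opetest} is $\Gamma(y^\varepsilon)$.

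Fix $M$ and put $M'=2M+b+2$. For small $s$, let $f_s=\prod_i(O_i)^{M'}_s(w_i)\in X$. By Lemma \ref{lem:multi},
\begin{equation}\label{eq:fs}
\|f_s\|\le Cs^{-b},\qquad\sup_y|\pr{f_s}y-\Gamma(y)|\le Cs^{M'-b}.
\end{equation}
Let $f=f_s-f_{s'}$ with $s'\in[s/2,s]$. Applying \eqref{eq:fs} to $y^s$ gives $|\pr{S_sf}y|\le Cs^{M'-b}$ for every test $y$. By parts (a) and (b) of Proposition \ref{prop:one}, it follows that $\|s^Hf^{\le M'}\|\le Cs^{M'-b}$. Projecting onto $V_{\le M}$ and using \eqref{eq:jordan}, we get
\[
\|f^{\le M}\|\le Cs^{M'-b-M-1}=Cs^{M+1}.
\]
Hence $f_s^{\le M}=C^{(M)}+O(s^{M+1})$ for some $C^{(M)}\in V_{\le M}$.

Now take $s=\varepsilon$. By \eqref{eq:fs} and Proposition \ref{prop:one}(a),
\[
\Gamma(y^\varepsilon)=\pr{S_\varepsilon f_\varepsilon}y+O(\varepsilon^M)=\pr{\varepsilon^Hf_\varepsilon^{\le M}}y+O(\varepsilon^{M-b})=\pr{\varepsilon^HC^{(M)}}y+O(\varepsilon^{M-b}).
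\]
Expansions are unique and tests separate fields. So the component of $C^{(M)}$ in $V_\Delta$ is the same for all $M>\re\Delta+b$, and we call it $C_\Delta$. Since $b$ does not depend on $M$, we obtain \eqref{eq:opetest} by using the last display at order $M+b+1$ and discarding the terms with $\re\Delta>M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ope}]
Let $C_\Delta$ be as in Proposition \ref{prop:ope}. Choose $L$ so that all $O'_j\in V_{\le L}$, and put $M_1=M+2l(L+1)$. For a large $M_2$, let
\[
g_\varepsilon=\prod_{j=1}^l(O'_j)^{M_2}_{\varepsilon^2}(z_j),\qquad\text{so that}\qquad\|g_\varepsilon\|\le C\varepsilon^{-2l(L+1)}.
\]
Apply Proposition \ref{prop:ope} at order $M_1$, after a fixed translation and dilation. It gives
\[
\Big\langle\prod_i(\varepsilon^HO_i)(z+\varepsilon w_i)\;g_\varepsilon\Big\rangle_{D,x}=\sum_{\re\Delta\le M_1}\big\langle(\varepsilon^HC_\Delta)(z)\;g_\varepsilon\big\rangle_{D,x}+O(\varepsilon^M).
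\]

It remains to replace $g_\varepsilon$ by $\prod_jO'_j(z_j)$ in each bracket. We compare both versions of a bracket with the expectation in which every field is replaced by its approximation of order $M_2$ at radius $\varepsilon^2$. By \eqref{eq:rate} with $R=c\varepsilon$, the errors are $O(\varepsilon^{M_2-a})$, for an exponent $a$ that does not depend on $M_2$. Choose $M_2\ge M+a$, and discard the terms with $M<\re\Delta\le M_1$. This gives \eqref{eq:ope}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mob}}

Fix $\varphi$, $z$, a field $O\in V_{\le L}$ and a large $M$. Let $c=\min\{1,|\varphi'(z)|/2\}$. For small $r$, the function
\[
F_r(K)=\big(O^M_{cr}(\varphi(z))\big)(\varphi(K))
\]
belongs to $X(B(z,r))$. It is defined for every $K$ by composing the functions $\chi_i$ of Section \ref{sec:not} with $\varphi$. Write $F_r=(f_r)_{z,r}$ and $v_r=r^Hf_r^{\le M}$. By \eqref{eq:jordan}, $\|f_r\|\le C_\eta r^{-L-\eta}$ for every $\eta>0$.

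Call $(D,x)$ \emph{admissible} if $z\in D\setminus\{x\}$ and $\varphi$ is finite on $\overline D$. For such a domain, let $\overline B(z,R)\subset D\setminus\{x\}$ and $g\in X(\R^3\setminus\overline B(z,R))$, and put $\tilde g=(g/W_\varphi)\circ\varphi^{-1}$. We compute $E_{D,x}[F_rg]$ in two ways. By \eqref{eq:cov} and \eqref{eq:approx},
\begin{equation}\label{eq:m1}
E_{D,x}[F_r\,g]=\langle O(\varphi(z))\,\tilde g\rangle_{\varphi(D),\varphi(x)}+O(r^{M-L-1}\|g\|).
\end{equation}
By \eqref{eq:oneball},
\begin{equation}\label{eq:m2}
E_{D,x}[F_r\,g]=\langle v_r(z)\,g\rangle_{D,x}+O(r^{M-L-1}\|g\|).
\end{equation}

The functionals $v\mapsto\langle v(z)\,g\rangle_{D,x}$ with admissible $(D,x)$ separate the points of $V_{\le M}$. To see this, take finitely many tests that separate them, shrink these tests by a common small factor, and translate them to $z$. This only composes the functionals with an invertible map $\lambda^{-H}$.

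By \eqref{eq:m1} and \eqref{eq:m2}, it follows that $v_r$ converges to a field $v$ such that
\[
\langle v(z)\,g\rangle_{D,x}=\langle O(\varphi(z))\,\tilde g\rangle_{\varphi(D),\varphi(x)}
\]
for all admissible $(D,x)$ and all $g$. This identity determines $v$. So $v$ does not depend on $L$ or $M$, and it is linear in $O$. We set $\varphi^*_zO=v$. If $\varphi(w)=\lambda w+a$, then \eqref{eq:scale} gives $v=\lambda^{-H}O$.

The component of $v_r$ in $V_\Delta$ is $O(r^{\re\Delta-L-2\eta})$. Hence $v\in V_{\le L}$. Next, the maps $w\mapsto(\varphi(z+rw)-\varphi(z))/(cr)$ and $w\mapsto(T(z+rw)-T(z))/(cr)$ differ by $O(r)$ on $\D$. Regular observables are built from Lipschitz functions. So replacing $\varphi$ by $T$ changes $f_r$ by $O(r^{1-L-\eta})$ in norm. The same estimate on components now gives $\varphi_z^*O-T_z^*O\in V_{\le L-1}$.

Finally, \eqref{eq:m1} says that $F_r$ is an $M$-approximation of $\varphi^*_zO$ at $z$ in every admissible domain. Take such approximations for each pair $(O_i,z_i)$, apply \eqref{eq:cov} to their product, and let $r\to0$. Lemma \ref{lem:multi} gives \eqref{eq:mob}. \qed

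\subsection{Proof of Corollary \ref{cor}}

All correlation functions in this proof are taken in $(\D,0)$. Let $h=\mathbf 1\{K\cap\D\ne\emptyset\}\in X$ and $\psi=h^{1+\alpha}$, where $V_\Delta=\{0\}$ for $\Delta\notin\Sigma$.

\medskip\noindent\emph{Proof of (i).} Write $r^Hh^\Delta=\sum_kr^\Delta(\log r)^kh^{\Delta,k}$, so that $h^{1+\alpha,0}=\psi$. Let $\overline B(z_0,2R)\subset\D\setminus\{0\}$ and $g\in X(\R^3\setminus\overline B(z_0,2R))$. Let $Q\subset B(z_0,R)$ be a small dyadic cube. By Theorem \ref{thm:HLS}(c), the quantity
\[
r^{-1-\alpha}\int_QE_{\D,0}[h_{z,r}\,g]\,dz
\]
converges as $r\to0$. Compare this with \eqref{eq:oneball} for $M=2>1+\alpha$. Uniqueness of expansions gives
\[
\int_Q\langle h^{\Delta,k}(z)\,g\rangle\,dz=0\qquad\text{if }\re\Delta\le1+\alpha\text{ and }(\Delta,k)\ne(1+\alpha,0).
\]
The integrand is continuous, so $\langle h^{\Delta,k}(z_0)\,g\rangle=0$ for all such $z_0$ and $g$. The zero family is therefore an $M$-approximation of each of these fields in $(\D,0)$. By Lemma \ref{lem:multi}, every correlation function containing one of them vanishes.

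The asymptotics in (i) now follow from \eqref{eq:main} with $f_i=h$, since $\Sigma$ has finitely many points with $\re\Delta\le2$. For $n=1$, Theorem \ref{thm:HLS}(a) gives $\langle\psi(z)\rangle=c_*c_z$. So $c_z$ is smooth by Theorem \ref{thm:spec}(ii). We have also shown that
\begin{equation}\label{eq:eig}
\langle(r^H\psi)(z)\rangle=c_*\,r^{1+\alpha}c_z.
\end{equation}

\medskip\noindent\emph{Proof of (ii).} Apply Proposition \ref{prop:ope} to the tip test $(\D,0,1)$, with $n=1$, $O_1=\psi$ and $|w_1|=1/2$. Together with \eqref{eq:eig}, this gives \eqref{eq:cx}.

Let $d=\min\{t,1-t\}$. By \eqref{eq:der}, \eqref{eq:scale} and \eqref{eq:eig},
\[
|c^{(k)}(t)|\le C_kd^{-1-\alpha-k}\qquad\text{for every }k.
\]
Let $\Psi$ be the remainder in \eqref{eq:cx}, or the remainder $c(t)-b_2(1-t)^{1-\alpha}$ near $t=1$. Then $|\Psi|\le Cd^a$, with $a=M-1-\alpha$ in the first case and $a=1-\alpha+\delta_0$ in the second. In both cases, $|\Psi^{(k)}|\le C_kd^{-2-\alpha-k}$.

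Apply \eqref{eq:interp} on the interval of radius $d/2$ about $t$, with $\tau=d^{1+\eta}$ and with $k$ large in terms of $a$, $j$ and $\eta$. We get $|\Psi^{(j)}(t)|\le Cd^{a-j-j\eta}$ for every $\eta>0$. Since $M$ and $\eta$ are arbitrary, both claims about derivatives follow, provided $\delta\le\delta_0/2$.

\medskip\noindent\emph{Proof of (iii).} By (ii) and Theorem \ref{thm:HLS}(b), $c^{(k)}(t)$ is asymptotic to $b_1\frac{d^k}{dt^k}t^{-1-\alpha}$ as $t\to0$. So we can choose $z$ with $c^{(k)}(|z|)\ne0$. Let $w=z/(2|z|)$. By \eqref{eq:eig} and Taylor's formula, the expansion of $\langle(\varepsilon^H\psi)(z+\varepsilon w)\rangle$ contains a non-zero multiple of $\varepsilon^{1+\alpha+k}$. By Theorem \ref{thm:ope} and uniqueness of expansions, $1+\alpha+k\in\Sigma$. \qed

\begin{thebibliography}{99}\small
\bibitem{Abd} A. Abdesselam. Towards three-dimensional conformal probability. arXiv:1511.03180.
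\bibitem{AR} D. Adame-Carrillo and W. M. Ruszel. The fermionic DGFF and its scaling limit logCFT. arXiv:2508.03972.
\bibitem{ABNW} M. Aizenman, A. Burchard, C. M. Newman and D. B. Wilson. Scaling limits for minimal and random spanning trees in two dimensions. \emph{Random Structures Algorithms} 15 (1999).
\bibitem{ACHS} O. Angel, D. A. Croydon, S. Hern\'andez-Torres and D. Shiraishi. Scaling limits of the three-dimensional uniform spanning tree and associated random walk. \emph{Ann. Probab.} 49 (2021).
\bibitem{BP} R. Burton and R. Pemantle. Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances. \emph{Ann. Probab.} 21 (1993).
\bibitem{CLS} G. Cai, X. Li and D. Shiraishi. Characterization and scaling limit of three-dimensional loop-erased random walk and random-walk loop-catchers. arXiv:2610.12047.
\bibitem{CF} F. Camia and Y. Feng. The percolation energy field and its logarithmic partner. arXiv:2508.16047.
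\bibitem{CHI} D. Chelkak, C. Hongler and K. Izyurov. Correlations of primary fields in the critical Ising model. arXiv:2103.10263.
\bibitem{GMR} A. Giuliani, V. Mastropietro and S. Rychkov. Gentle introduction to rigorous Renormalization Group: a worked fermionic example. arXiv:2008.04361.
\bibitem{Had} J. Hadamard. Essai sur l'\'etude des fonctions donn\'ees par leur d\'eveloppement de Taylor. \emph{J. Math. Pures Appl.} (4) 8 (1892), 101--186.
\bibitem{HLS} S. Hern\'andez-Torres, X. Li and D. Shiraishi. Sharp one-point estimates and Minkowski content for the scaling limit of three-dimensional loop-erased random walk. arXiv:2403.07256.
\bibitem{JL} A. Jego and T. Lupu. Three-dimensional Brownian loop soup clusters. arXiv:2601.04840.
\bibitem{Kad} L. P. Kadanoff. Operator algebra and the determination of critical indices. \emph{Phys. Rev. Lett.} 23 (1969).
\bibitem{Koz} G. Kozma. The scaling limit of loop-erased random walk in three dimensions. \emph{Acta Math.} 199 (2007), 29--152.
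\bibitem{Law80} G. F. Lawler. A self-avoiding random walk. \emph{Duke Math. J.} 47 (1980).
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.} 32 (2004).
\bibitem{LS} X. Li and D. Shiraishi. One-point function estimates for loop-erased random walk in three dimensions. \emph{Electron. J. Probab.} 24 (2019).
\bibitem{LSnat} X. Li and D. Shiraishi. Convergence of three-dimensional loop-erased random walk in the natural parametrization. arXiv:1811.11685.
\bibitem{Lyo} R. Lyons. Determinantal probability: basic properties and conjectures. \emph{Proceedings of the ICM 2014}; arXiv:1406.2707.
\bibitem{Pol} A. M. Polyakov. Conformal symmetry of critical fluctuations. \emph{JETP Lett.} 12 (1970).
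\bibitem{SS} A. Sapozhnikov and D. Shiraishi. On Brownian motion, simple paths, and loops. \emph{Probab. Theory Related Fields} 172 (2018).
\bibitem{Sch} O. Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. \emph{Israel J. Math.} 118 (2000).
\bibitem{S} D. Shiraishi. Growth exponent for loop-erased random walk in three dimensions. \emph{Ann. Probab.} 46 (2018).
\bibitem{WF} K. J. Wiese and A. A. Fedorenko. Field theories for loop-erased random walks. \emph{Nuclear Phys. B} 946 (2019).
\bibitem{Wil96} D. B. Wilson. Generating random spanning trees more quickly than the cover time. \emph{Proceedings of the 28th ACM Symposium on Theory of Computing}, 1996.
\bibitem{Wil69} K. G. Wilson. Non-Lagrangian models of current algebra. \emph{Phys. Rev.} 179 (1969).
\end{thebibliography}

\end{document}
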